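# Hydrodynamics of the boundary-driven Ising lattice gas on Sierpinski carpets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the hydrodynamic limit for Kawasaki dynamics of the ferromagnetic Ising lattice gas on every generalized Sierpinski carpet. No gradient condition is imposed, the temperature is arbitrary, and the spectral dimension may exceed two. The density solves $\partial_t\rho=\Delta\Phi(\rho)$, where $\Delta$ is the Laplacian of the carpet and $\Phi$ is determined by the free energy and a variational conductivity. When two phases coexist, this is a Stefan problem. Reservoirs faster or slower than an explicit threshold produce Dirichlet or Neumann conditions. For fast reservoirs we also identify the stationary profile and prove Fick's law.

## 1. Introduction

This article derives the macroscopic transport law of an interacting lattice gas on infinitely ramified fractals.

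Chen and Gonçalves [CG] obtained the heat equation from symmetric simple exclusion on the Sierpinski gasket, and showed how the speed of the reservoirs selects the boundary condition. Their local averaging rests on a moving particle lemma [Ch1] that needs a space of bounded resistance. They posed the problem of hydrodynamic limits without translation invariance in spectral dimension $d_s\ge2$, and they suggested treating more general jump rates.

For simple exclusion the mean density solves a closed linear equation, so the problem reduces to the convergence of one random walk [J2, Fa]. The real difficulty appears once the rates depend on the configuration. The nonlinear results on fractals that we know of in the literature concern strongly recurrent graphs and currents of gradient type: zero-range dynamics [J1], weakly asymmetric exclusion [CHT, Ch2], and simple exclusion with a reaction term [vMT]. On the lattice, general reversible rates are handled by Varadhan's non-gradient method [Va, FUY, FGW]. Varadhan and Yau [VY] extended it to Gibbs measures under a strong mixing assumption.

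On a carpet, three ingredients of that method are missing. There are no translations and no linear functions. The energy measures are singular with respect to the volume, so local equilibrium is needed on a set of vanishing volume. Finally, at low temperature there is no uniform mixing assumption to rely on; see [Ve] for spontaneous magnetization on the carpet.

### 1.1. Results at a glance

**1.1.1. Conductivity and hydrodynamic limit (Theorems 1 and 2).** We allow any generalized Sierpinski carpet, any inverse temperature $\beta\ge0$, and any positive, finite-range, isotropic exchange rates in detailed balance. The Menger sponge is an example with $d_s>2$, and $\beta=0$ gives exclusion with speed change. We construct the conductivity and prove convergence of the density along the full sequence of scales, from any initial profile.

**1.1.2. Hydrostatics and Fick's law (Theorem 3).** The rescaled stationary current converges to the product of two factors. One is the conductance of the carpet. The other is the integral of the conductivity between the two reservoir chemical potentials.

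**1.1.3. Method and related work.** The proof has three main steps.

1. A random set of *marked* sites carries independent occupation variables. It provides an exact local measurement of the chemical potential, and an averaged moving particle lemma for all $d_s$ and $\beta$. The marks come from the Edwards–Sokal representation [ES].
2. We prove a substitute for Varadhan's theorem on closed forms that needs no translations and no Kawasaki spectral gap. As in [Va, FGW], we cut off by conditional expectation. The cuts follow the level sets of the cutoff functions of [BBK].
3. The effective energy is a locally symmetric Dirichlet form, so the uniqueness theorem of [BBKT] identifies it. Cao and Chen [CC1, CC2] use that theorem in a similar way for one-particle problems.

An entropy dissipation argument, in the spirit of [FS], then shows that coexistence regions carry no additional current. Phase coexistence in a gradient lattice model was treated by Rezakhanlou [Re].

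### Organization of the paper

The model is defined in §2 and the results are stated in §3. Replacement lemmas are proved in §4, the localization of closed forms in §5, and Theorem 1 with the local form of Fick's law in §6. Theorems 2 and 3 are proved in §7 and §8, and §9 lists what remains open. Appendix A contains the Ising estimates.

## 2. Model

### 2.1. Generalized Sierpinski carpets

Fix $d\ge2$ and $L\ge3$. Divide $[0,1]^d$ into $L^d$ equal closed cubes, and let $K_1$ be the union of $M$ of them. As in [BBKT], we assume:

- $K_1$ is invariant under the isometries of $[0,1]^d$ and contains its edges;
- the interior of $K_1$ is connected;
- for every cube $B$ made of $2^d$ cubes of a common level, the interior of $K_1\cap B$ is empty or connected.

Iterating the pattern gives the carpet $K$, with normalized Hausdorff measure $m$. A *cell* of level $n$ is the part of $K$ in one of the $M^n$ retained cubes of side $L^{-n}$. Let $\partial_-K$ and $\partial_+K$ be the faces $x_1=0$ and $x_1=1$. Let $M_\partial$ be the number of level-one cells touching a given face.

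Let $V_N\subset\mathbb Z^d$ be the set of level-$N$ cells, with nearest-neighbor edges. Its graph distance $d(\cdot,\cdot)$ is comparable to the Euclidean distance (see [BBKT, §2.2] and [Ka]), and $B(x,r)$ denotes a graph ball. The sites touching $\partial_\pm K$ form $\partial_\pm V_N$.

A *$k$-block* is the set of sites in a cell of level $N-k$. We denote the block and the cell by the same letter, and write $Q_k(x)$ for the $k$-block containing $x$. Functions on $V_N$ are also viewed as step functions on $K$. We write $\mathrm{Av}$ for an average and $(f,g)=\int fg\,dm$.

### 2.2. Kawasaki dynamics on the carpet

For $\eta\in\{0,1\}^{V_N}$, write $|\eta|_A=\sum_{x\in A}\eta_x$. For $p\in(0,1)$ set $\lambda(p)=\log\frac p{1-p}$ and
$$\pi_p(\eta)\propto\exp\Big(\beta\sum_{\text{edges }xy}(2\eta_x-1)(2\eta_y-1)+\lambda(p)|\eta|_{V_N}\Big).$$
Zero magnetic field corresponds to $p=1/2$. We put $\mathcal G=(0,1)\setminus\{1/2\}$.

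Let $\eta^{xy}$ be obtained by exchanging two occupation variables, and $\eta^x$ by flipping one. Put $\nabla_{xy}F=F(\eta^{xy})-F(\eta)$. Let $D_xF$ be the value of $F$ with $x$ occupied minus its value with $x$ vacant. Define
$$\mathcal L_NF=\sum_e c_e\nabla_eF+b^{-N}\sum_{a\in\partial_-V_N\cup\partial_+V_N}c_a\,[F(\eta^a)-F(\eta)],\qquad 0<b\le\infty .$$
The value $b=\infty$ is the closed system.

The rate $c_e(\eta)>0$ is a fixed function of the sites and occupation variables within a fixed distance of $e$. It is invariant under the isometries of $\mathbb Z^d$ and satisfies detailed balance for $\pi_p$. Metropolis and heat-bath rates are examples. The rates $c_a$ are bounded above and below by positive constants. On $\partial_\pm V_N$ they satisfy detailed balance for $\pi_{p_\pm}$, where $p_\pm\in(0,1)$.

## 3. Hydrodynamic limits: statement of results

### 3.1. Laplacian and Dirichlet form

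Let $(\mathcal E,\mathcal F)$ be the canonical Dirichlet form on $L^2(K,m)$, with generator $\Delta$. Its energy measures are normalized by $\Gamma(f)(K)=\mathcal E(f)$. We always take quasi-continuous versions. We use four known facts.

**(K1)** [BB, BBKT] The form is strongly local, regular and conservative, and it has compact resolvent. There is $R>0$ such that $\mathcal E(f)$ equals $R^n$ times the sum of the energies of the rescaled restrictions of $f$ to the level-$n$ cells. A continuous function belongs to $\mathcal F$ exactly when these restrictions do. Sub-Gaussian heat kernel bounds hold with walk dimension $d_w\ge2$, where
$$\theta:=MR=L^{d_w}.$$
The case $d_s>2$ is the case $R<1$.

**(K2)** [BBK, An] For balls $B\subset K$ of radius $r$,
$$\int_B(f-f_B)^2dm\le Cr^{d_w}\,\Gamma(f)(CB).$$
Moreover, for some $\alpha>0$, each such ball has a continuous cutoff $\phi\in\mathcal F$, equal to $1$ on $\frac12B$ and to $0$ off $B$, such that for all balls $B'$ of radius $s\le r$,
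$$\int_{B'}f^2d\Gamma(\phi)\le C(s/r)^\alpha\Big(\Gamma(f)(2B')+s^{-d_w}\int_{2B'}f^2dm\Big).$$

**(K3)** $\Gamma(f)$ gives no mass to the faces of cells [CC1, Corollary 4.9] or to the level sets of $f$ [BBKT, §2.1].

**(K4)** [BBKT, Theorem 1.2] Up to a constant, $\mathcal E$ is the only nonzero local, regular, conservative Dirichlet form invariant under the local symmetries of $K$.

We use (K4) as follows. Let $\mathcal A$ be a strongly local Dirichlet form on $\mathcal F$, comparable to $\mathcal E$, whose energy measures do not charge faces of cells. Suppose $\Gamma_{\mathcal A}(f)(Q)=\Gamma_{\mathcal A}(f')(Q')$ whenever an isometry of cells carries $f|_Q$ to $f'|_{Q'}$. Then the extension of $f|_Q$ by reflections has energy $M^n\Gamma_{\mathcal A}(f)(Q)$, where $n$ is the level of $Q$. This gives the invariance in [BBKT, Definition 2.15], so $\mathcal A$ is a multiple of $\mathcal E$.

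Let $P_Nf:V_N\to\mathbb R$ be the function of cell averages of $f$. For $u:V_N\to\mathbb R$ put
$$\nabla_{xy}u=u(y)-u(x),\qquad \mathcal E_N(u)=R^N\sum_e(\nabla_eu)^2,\qquad \ell_u(\eta)=\sum_xu(x)\eta_x .$$
For $\varphi\in\mathcal F$ we abbreviate $\ell_\varphi=\ell_{P_N\varphi}$.

### 3.2. Free energy and conductivity

The pressure $\mathsf P(\lambda)=\lim_N M^{-N}\log E_{\pi_{1/2}}e^{\lambda|\eta|_{V_N}}$ exists, because a $k$-block has $o(M^k)$ boundary edges. It is strictly convex (§4.2), and it is smooth off $0$ by the Lee–Yang theorem.

Let $s$ be its Legendre transform on $[0,1]$. Define $\mathsf p:[0,1]\to[0,1]$ by $\lambda(\mathsf p(\rho))=s'(\rho)$. This function is continuous and nondecreasing. Its only possible plateau is the coexistence interval $\mathsf p^{-1}(1/2)$.

A *form* is a family $\omega=(\omega_e)$ with $\omega_e(\eta^e)=-\omega_e(\eta)$. Set
$$\langle\omega,\omega'\rangle_\mu=\tfrac12R^N\sum_eE_\mu[c_e\omega_e\omega_e'].$$
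A function of sites multiplies a form through its mean over the endpoints of each edge. A *local corrector* is a sequence $G_N=\sum_xg_{N,x}$ in which $g_{N,x}$ depends only on sites at bounded distance from $x$, and $R^N\sum_x\|g_{N,x}\|_\infty^2$ is bounded.

**Theorem 1 (Conductivity).** *There is a continuous function $\sigma$ on $\mathcal G$ such that, for every $\varphi\in\mathcal F$,*
$$\sigma(p)\,\mathcal E(\varphi)=\inf_G\liminf_{N}\|\nabla(\ell_\varphi+G_N)\|_{\pi_p}^2=\inf_G\limsup_{N}\|\nabla(\ell_\varphi+G_N)\|_{\pi_p}^2 ,$$
*where the infima run over local correctors. The function $\mathsf D(p)=\sigma(p)/(p(1-p))$ is bounded above and below by positive constants.*

We define
$$\Psi(p)=\int_0^p\mathsf D(q)\,dq,\qquad\Phi=\Psi\circ\mathsf p,\qquad b_*=RM_\partial .$$
Off the coexistence interval, $\Phi'=\sigma(\mathsf p)\,s''$. This is the Einstein relation.

### 3.3. Weak formulation

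We say that $u\in\mathcal F$ has *boundary values* $\alpha_\pm$ if it is an $\mathcal F$-limit of continuous functions equal to $\alpha_\pm$ near $\partial_\pm K$. For $b<b_*$, let $\mathcal F_b$ consist of the functions with boundary values $0$. For $b>b_*$, let $\mathcal F_b=\mathcal F$.

**Definition 3.1.** A measurable $\rho:[0,\infty)\times K\to[0,1]$ is a weak solution of $\partial_t\rho=\Delta\Phi(\rho)$ started from $\rho_0$ if:

1. $\Phi(\rho)\in L^2_{\rm loc}([0,\infty);\mathcal F)$;
2. $(\rho_t,\varphi)=(\rho_0,\varphi)-\int_0^t\mathcal E(\Phi(\rho_u),\varphi)\,du$ for all $t\ge0$ and $\varphi\in\mathcal F_b$;
3. when $b<b_*$, $\Phi(\rho_t)$ has boundary values $\Psi(p_\pm)$ for almost every $t$.

### 3.4. Hydrodynamic and hydrostatic limits

Let $\eta^N_t$ be the process generated by $\theta^N\mathcal L_N$.

**Theorem 2 (Hydrodynamic limit).** *Let $\beta\ge0$ and $b\ne b_*$, and let $\rho_0:K\to[0,1]$ be measurable. Suppose that $(\eta_0^N,f)\to(\rho_0,f)$ in probability for every $f\in C(K)$. Then there is a unique weak solution $\rho$ started from $\rho_0$, and*
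$$(\eta^N_t,f)\longrightarrow(\rho_t,f)\quad\text{in probability, for all }t\ge0\text{ and }f\in C(K).$$

Let $\mathsf h$ minimize the energy among functions with boundary values $0$ and $1$. Let $\mathcal J_N$ be the stationary mean current from $\partial_-V_N$ to $\partial_+V_N$ for the unaccelerated generator $\mathcal L_N$.

**Theorem 3 (Hydrostatics and Fick's law).** *Let $b<b_*$. Every limit point of the stationary law of the density is carried by profiles $\varrho$ satisfying*
$$\Phi(\varrho)=(1-\mathsf h)\Psi(p_-)+\mathsf h\,\Psi(p_+).$$
*Moreover,*
$$\lim_{N\to\infty}R^N\mathcal J_N=\mathcal E(\mathsf h)\,\big(\Psi(p_-)-\Psi(p_+)\big).$$

The first identity determines $\varrho$ wherever its right side differs from $\Psi(1/2)$. Without phase coexistence, it determines $\varrho$ everywhere.

### 3.5. Heuristics for the hydrodynamic equation

For a probability measure $\mu$ with density $f=d\mu/d\pi_p$, define the *force* $\xi$ and the *dissipation* $\mathcal I$ by
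$$\xi_e=\frac{2\nabla_ef}{f(\eta)+f(\eta^e)},\qquad i_e=E_\mu[c_e\xi_e^2],\qquad\mathcal I(\mu)=\|\xi\|_\mu^2,$$
with $0/0=0$. They do not depend on $p$. Detailed balance gives, for every form $\omega$,
$$\langle\xi,\omega\rangle_\mu=\langle\nabla f,\omega\rangle_{\pi_p}=-R^N\sum_eE_\mu[c_e\omega_e].\tag{3.1}$$
In particular, $\mathcal I(\mu)=\sup_\omega\{2\langle\xi,\omega\rangle_\mu-\|\omega\|_\mu^2\}$ is convex in $\mu$.

By (3.1), the bulk contribution to $\frac d{dt}E(\eta_t^N,\varphi)$ is $-\langle\xi,\nabla\ell_\varphi\rangle_\mu$. Our task is to replace it by $-\mathcal E(\Phi(\rho),\varphi)$. The reservoirs contribute a term of order $\theta^Nb^{-N}M_\partial^N/M^N=(b_*/b)^N$, which explains the threshold.

## 4. Replacement lemmas

Constants $C,c>0$ never depend on $N$ or on the block level.

### 4.1. Functional inequalities

By (K2), each level $n$ has a continuous partition of unity $(\psi_Q)\subset\mathcal F$, indexed by cells, with $\psi_Q$ supported within $L^{-n}/4$ of $Q$. By self-similarity we can make $\psi_Q$ depend only on the arrangement of the cells near $Q$. Taking $f=1$ in (K2) gives $\kappa<1$ such that
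$$\Gamma(\psi_Q)(Q')\le CR^{n+i}\kappa^i\qquad\text{for cells $Q'$ of level }n+i.\tag{4.1}$$

Let $\mathcal C$ be the span of all the $\psi_Q$. Put $\chi_Q=P_N\psi_Q$ and $I_Nu=\sum_{x\in V_N}u(x)\psi_x$. The Poincaré inequality and (4.1) give
$$R^N(\nabla_eP_Nf)^2\le C\,\Gamma(f)(B(e,C)),\qquad\Gamma(I_Nu)(x)\le CR^N\!\!\sum_{e\subset B(x,C)}\!\!(\nabla_eu)^2 .\tag{4.2}$$
Also $\|I_Nu-u\|_{L^2(m)}^2\le C\theta^{-N}\mathcal E_N(u)$. Hence every $k$-block satisfies the discrete Poincaré inequality $\sum(u-\mathrm{Av}\,u)^2\le C\theta^k\sum(\nabla u)^2$.

**Lemma 4.1.**

*(a) If $u_N$ is bounded in $L^2(m)$ and $\mathcal E_N(u_N)$ is bounded, then along a subsequence $u_N\to u$ in $L^2(m)$ and $I_Nu_N\to u$ weakly in $\mathcal F$.*

*(b) $\mathcal C$ is dense in $\mathcal F$ and in $C(K)$.*

*(c) A weakly convergent sequence in $\mathcal F$ converges in $L^2(\Gamma(\psi))$ for $\psi\in\mathcal C$, and in $\Gamma(\varphi)$-measure for $\varphi\in\mathcal F$.*

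*Proof.* Part (a) follows from (4.2) and compactness of the resolvent. For (b), $I_nP_nf\to f$ weakly when $f\in\mathcal F$, and uniformly when $f\in C(K)$. For (c), sum (K2) over balls of radius $s$ to get
$$\int f^2d\Gamma(\psi)\le C_\psi s^\alpha\big(\mathcal E(f)+s^{-d_w}\|f\|_2^2\big).$$
This proves the first assertion, and (b) gives the second. ∎

We note that $b_*\ge2$. To see this, take a function of the first coordinate that climbs from $0$ to $1$ inside the second level-one slab. Let it make $2^{N-1}$ equal steps, at the slices whose remaining base-$L$ digits lie in $\{0,L-1\}$. Its energy $\mathcal E_N$ is at most $C(b_*/2)^N$, and at least $c$ by the Poincaré inequality. We enlarge $\kappa$ so that $\kappa\ge\max(1/\theta,1/b_*)$.

Call a weight $w\ge0$ on $V_N$ *$k$-diffuse* if $w(Q)\le CR^{-i}\kappa^{k-i}$ for all $i$-blocks $Q$ with $i\le k$. In particular, $\max w\le C\kappa^k$. We use four examples:

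- the constant $\theta^{-k}$;
- $b_*^{-k}$ times the indicator of a face of a $k$-block;
- $(\mathrm{osc}_{B(x,2)}\chi_Q)^2$, for a $k$-block $Q$;
- $R^{-N}\Gamma(\psi)(B(x,C))$, for $\psi\in\mathcal C$ and $k=N$.

For $g\ge0$ on $V_N$ set
$$W_kg(x)=\sum_{i=0}^k\Big(R^i\sum_{Q_i(x)}g^2\Big)^{1/2}.$$

**Lemma 4.2.** *Suppose $|\nabla_{xy}u|\le g_x$ whenever $x\sim y$.*

*(a) For $j\le k$, $\ |\mathrm{Av}_{Q_j(x)}u-\mathrm{Av}_{Q_k(x)}u|\le CW_kg(x)$.*

*(b) If $w$ is $k$-diffuse and $k'\le k$, then $\sum_Q w\,(W_{k'}g)^2\le C\kappa^{k-k'}\sum_Qg^2$ on each $k$-block $Q$.*

*(c) The averages of $u$ over a $k$-block $Q$ and over one of its faces differ by at most $C(R^k\sum_Qg^2)^{1/2}$. The same holds for two adjacent $k$-blocks, with the sum taken over both.*

*Proof.* By the Poincaré inequality, the averages over $Q_{i-1}(x)$ and $Q_i(x)$ differ by at most $C(R^i\sum_{Q_i(x)}g^2)^{1/2}$. This gives (a). Part (b) is Minkowski's inequality. For (c), apply (a) and (b) to the face weight, and use $M_\partial^{-k}\le R^k$ for the edges between the two blocks. ∎

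The next lemma is proved in Appendix A. Here $E=E_{\pi_p}$, and $\|\cdot\|$ is the $L^2(\pi_p)$ norm.

**Lemma 4.3.** *Let $p\in\mathcal G$. The following hold with constants depending on $p$.*

*(M1) Changing the boundary condition on $B(x,r)$ changes the mean of $\eta_x$ by at most $Ce^{-cr}$. Consequently, sites at distance at least $r$ from a set $A$ affect the law of $\eta_A$ by at most $C|A|e^{-cr}$ in total variation.*

*(M2) For every set $S$, $\mathrm{Cov}(\eta_y,\eta_z\mid\eta_S)$ is nonnegative and has mean at most $Ce^{-cd(y,z)}$. If $|\phi|\le1$ depends on $\eta_A$, and $S\subset S'$ with $d(S'\setminus S,A)\ge r$, then*
$$E\big|E[\phi\mid\eta_{S'}]-E[\phi\mid\eta_S]\big|\le C|A|^2e^{-cr}.$$

*(M3) If $U'$ is the $r$-neighborhood of $U$, then*
$$\|F-E[F\mid\eta_{U^c}]\|^2\le C\sum_{y\in U'}\|D_yF\|^2+C|U'|^2e^{-r^c}\|F\|_\infty^2 .$$

### 4.2. Marked sites and the moving particle lemma

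In this subsection $p\in(0,1)$ is arbitrary, and constants do not depend on it.

**Paths.** Take a path of length $n$ from a particle at $a$ to a hole at $a'$. Move the last particle on the path to $a'$, then the preceding particle to the place just vacated, and so on. This realizes the exchange $aa'$ and uses each edge once. Every intermediate configuration differs from the initial one at no more than four sites. Thus changes of variables have bounded Gibbs factors and at most $Cn^4$ preimages, and
$$\|\nabla_{aa'}F\|_{L^q}\le Cn^4\sum_{e\in\text{path}}\|\nabla_eF\|_{L^q},\qquad q=1,2.\tag{4.3}$$

**Marks.** Given $\eta$, mark each site $x$ of even coordinate sum, independently, with probability
$$\exp\Big(-\beta\sum_{y\sim x}\big[(2\eta_x-1)(2\eta_y-1)+1\big]\Big)\ge e^{-4d\beta}.$$
Let $T$ be the marked set. The marking probability cancels the interaction at $x$, and even sites are not adjacent. Therefore, under $\pi_p$,

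> given $T$ and $\eta_{T^c}$, the variables $(\eta_x)_{x\in T}$ are independent Bernoulli($p$).

In particular, the particle number has variance at least $cp(1-p)M^N$. So $\mathsf P$ is strictly convex.

Let $x^*$ be the marked site nearest to $x$, with a fixed rule for ties. Its distance to $x$ has exponential tails, uniformly in $\eta$. Expressions involving $x^*$ are set to zero if $T=\emptyset$. Define
$$h_x(\eta)=E[\eta_{x^*}\mid\eta],\qquad U_\mu(x)=E_\mu h_x,\qquad u_F(x)=E_{\pi_p}[D_{x^*}F].$$

For $x\sim y$, exchangeability gives
$$p(1-p)\nabla_{xy}u_F=E[F(h_y-h_x)]=E[\eta_{x^*}(1-\eta_{y^*})\nabla_{x^*y^*}F].$$
Sum over the values of $(x^*,y^*)$ and decompose each exchange along a path. This yields functions $a_e^{xy,r}$, for $e\subset B(x,r)$, that depend only on $\eta_{B(x,r)}$ and satisfy
$$E[F(h_y-h_x)]=\sum_{r\ge1}\sum_eE[a_e^{xy,r}\nabla_eF],\qquad|a_e^{xy,r}|\le Ce^{-cr}.\tag{4.4}$$

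Fix a small $c>0$ and put
$$g_x(F)^2=\sum_ee^{-cd(e,x)}\|\nabla_eF\|^2,\qquad g_x(\mu)^2=\sum_ee^{-cd(e,x)}i_e .$$
Using (4.3), (4.4) and $E|\nabla_ef|\le C\sqrt{i_e}$, we obtain, for $x\sim y$,
$$\|\nabla_{x^*y^*}F\|\le Cg_x(F),\qquad|\nabla_{xy}u_F|\le\frac{Cg_x(F)}{\sqrt{p(1-p)}},\qquad|\nabla_{xy}U_\mu|\le Cg_x(\mu).\tag{4.5}$$

**Lemma 4.4 (Averaged moving particle lemma).** *Let $U$ be a connected union of boundedly many $k$-blocks, let $A$ be one of them, and let $w$ be $k$-diffuse. Then*
$$\sum_{x\in U}w(x)\,\mathrm{Av}_{y\in A}\big(\|\nabla_{x^*y^*}F\|^2+\|\nabla_{xy}F\|^2\big)\le C\sum_{x\in U}g_x(F)^2 .$$

*Proof.* Write $g=g(F)$ and $\delta(x,y)=\|\nabla_{x^*y^*}F\|$. Exchanges of marked sites preserve the measure. Conjugating by the exchange $x^*x'^*$ therefore gives, for $x\sim x'$,
$$|\delta(x',y)-\delta(x,y)|\le2\|\nabla_{x^*x'^*}F\|\le Cg_x .$$
Since $\delta(y,y)=0$, Lemma 4.2(a) and (c) give
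$$\delta(x,y)\le C\Big(W_kg(x)+W_kg(y)+\big(R^k\textstyle\sum_Ug^2\big)^{1/2}\Big).$$
Now use $w(U)\le CR^{-k}$, and apply Lemma 4.2(b) to $w$ and to $\theta^{-k}$.

For the second term, two even sites are both marked with conditional probability at least $c$. An odd site is handled by conjugating with a neighboring exchange. Hence $\|\nabla_{xy}F\|\le C(\delta(x,y)+g_x+g_y)$, and $g\le W_kg$. ∎

### 4.3. Density replacement lemmas

Write $\bar h_j(x)$ and $\bar\eta_j(x)$ for the averages of $h$ and $\eta$ over $Q_j(x)$.

**Lemma 4.5 (Two blocks).** *If $w$ is $N$-diffuse and $j\le N-n$, then*
$$R^N\sum_xw(x)\,E_\mu\big(\bar h_j(x)-\bar h_{N-n}(x)\big)^2\le C\kappa^{n/2}\mathcal I(\mu)^{1/2}+CM^{-j}.$$

*Proof.* Fix $y$. Let $x^\circ$ be the marked site nearest to $x$ other than $y^*$, and put $Z(x,y)=E_\mu[\eta_{x^\circ}\eta_{y^*};\,|T|\ge2]$. The marks are independent given $\eta$, so
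$$|Z(x,y)-E_\mu[h_xh_y]|\le Ce^{-cd(x,y)}.$$
Exchanging $x^\circ$ and $x'^\circ$ leaves $\eta_{y^*}$ unchanged. The proof of (4.5) thus gives $|Z(x',y)-Z(x,y)|\le Cg_x(\mu)$ for $x\sim x'$, uniformly in $y$.

Apply Lemma 4.2(a) in the first variable, and average $y$ over each of the two blocks. This bounds the expectation in the statement by $CW_{N-n}g(x)+CM^{-j}$. Conclude by Lemma 4.2(b) and Cauchy–Schwarz. ∎

Let $\mathcal M$ be the set of profiles $K\to[0,1]$, which is compact in the weak topology. Given $N$-diffuse weights $w$, a property holds at *typical sites* if the exceptional set has $R^Nw$-mass tending to zero. If $\mathcal I(\mu_N)$ is bounded, then $\max w\le C\kappa^N$ shows that $\sum_{B(x,r)}g(\mu_N)^2\to0$ at typical sites, for each $r$.

**Proposition 4.6 (Local equilibrium).** *Suppose that $\mathcal I(\mu_N)$ is bounded and that the law of $\eta$ in $\mathcal M$ converges to $\mathbb Q$.*

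*(a) $M^{-N}\mathrm{Ent}(\mu_N\mid\pi_{1/2})\to\int\!\!\int s(\varrho)\,dm\,d\mathbb Q$.*

*(b) If $\mathbb Q=\delta_\varrho$, then $I_NU_{\mu_N}\to\mathsf p(\varrho)$ weakly in $\mathcal F$, and $\mathcal E(\mathsf p(\varrho))\le C\liminf\mathcal I(\mu_N)$.*

*(c) Let $\mathbb Q=\delta_\varrho$. Fix $r$, $\varepsilon>0$ and a compact subset of $\mathcal G$. At typical sites $x$ where $U_{\mu_N}(x)$ lies in that subset, the marginals of $\mu_N$ and $\pi_{U_{\mu_N}(x)}$ on $B(x,r)$ are $\varepsilon$-close.*

*Proof.* **One block.** Center the graph at typical sites and take a subsequential local limit, as in [GPV]. The limit measure lives on an infinite connected graph and is reversible for every exchange. Its marked variables are exchangeable. By de Finetti's theorem, they are independent given their frequency $\hat p=\lim_j\bar h_j$.

Conditionally on $\hat p$, this is the Gibbs equation with parameter $\hat p$ at even sites. Exchanges extend it to odd sites. So the limit is a mixture of Gibbs measures (compare [Ge]), where $\hat p=0$ and $\hat p=1$ give the empty and full configurations.

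Under a Gibbs measure of parameter $p$, the mean square of $\bar h_j-p$ is at most $CM^{-j}$. Also $\mathsf p(\bar\eta_j)\to p$ in probability, by the exponential Chebyshev inequality. Monotonicity makes this convergence uniform over $p$ and over Gibbs measures.

**Coarse graining.** Use the constant weight and Lemma 4.5, with $N\to\infty$ first and then $j,n\to\infty$. On average, $\mathsf p(\bar\eta_j(x))$ is close to $\bar h_{N-n}(x)$. The level sets of $\mathsf p$ are intervals on which $s$ is affine. By compactness it follows that
$$\mathrm{Av}_xE_{\mu_N}\big|\mathsf p(\bar\eta_{N-n})-\bar h_{N-n}\big|\to0,\qquad\mathrm{Av}_xE_{\mu_N}\big[s(\bar\eta_j)-s(\bar\eta_{N-n})\big]\to0.\tag{4.6}$$

**Proof of (a).** The lower bound holds for any measures $\mu_N$. It follows from the entropy inequality and the large deviation upper bound, with rate $\int s(\varrho)\,dm$, that the pressure provides.

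For the upper bound, the Shannon entropy of $\mu_N$ is at least the sum over $j$-blocks $Q$ of the entropy of $\eta_Q$ given $(\eta_{Q^c},|\eta|_Q)$. For fixed $j$, these conditional laws approach the canonical Gibbs measures on average, since $\mathrm{Av}_e\,i_e\to0$. The canonical free energy per site converges uniformly to $s$, by the usual subadditivity argument for the equivalence of ensembles [FV, Chapter 4]. So the relative entropy per site is at most $\mathrm{Av}_xE_{\mu_N}s(\bar\eta_j)+o(1)$. Now use (4.6).

**Proof of (b) and (c).** By (4.6), the average of $h$ over each fixed cell converges in probability to the average of $\mathsf p(\varrho)$. With (4.5) and Lemma 4.1, this proves (b).

Lemma 4.5 now gives $\lim_j\limsup_NR^N\sum_xw(x)\mathrm{Var}_{\mu_N}\bar h_j(x)=0$. If (c) failed, we could therefore choose failing sites $x_N$ whose local limit has a deterministic $\hat p$. It would equal $\lim U_{\mu_N}(x_N)\in\mathcal G$. By (M1), the Gibbs measure with that parameter is unique, which is a contradiction. ∎

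## 5. Localization of closed forms

Fix $p\in\mathcal G$, with $E$ and $\|\cdot\|$ as in Lemma 4.3. For forms we use the unnormalized quantities
$$|\omega|_q^2=\sum_e\|\omega_e\|_{L^q}^2,\qquad|\omega|_{[r]}^2=\sum_e\big\|E[\omega_e\mid\eta_{B(e,r)}]\big\|_{L^1}^2 .$$
Define the *slope* of a form by
$$(\Sigma\omega)_{xy}=\frac{\eta_x-\eta_y}{p(1-p)}\sum_{r,e}E[a_e^{xy,r}\omega_e].$$
By (4.4), $\Sigma\nabla F=\nabla\ell_{u_F}$ and $|\Sigma\omega|_2\le C|\omega|_1$.

Choose $i_0$ so that touching cells of one level are within graph distance $i_0$. For a $k$-block $Q$, let $Q^j$ be the union of the $k$-blocks within distance $ji_0$ of $Q$ in the graph $V_{N-k}$. Put $Q^+=Q^9$. Then $\chi_Q$ is supported in $Q^1$, and $d(Q^j,V_N\setminus Q^{j+1})>L^k$.

Only finitely many arrangements of cells occur in a fixed window containing $Q^+$. An arrangement that occurs at a large level $n$ also occurs at level $n+1$, inside a suitable corner cell. We fix a large $n_0$ at which all of them occur, and assume $N-k\ge n_0$.

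**Proposition 5.1.** *Let $\varepsilon>0$ and let $k$ be large. If $|1_{Q^+}\nabla F|_2\le1$, there is a function $G$ of $\eta_{Q^1}$, with $\|G\|_\infty\le C_\varepsilon C^k$, such that*
$$\nabla G=\chi_Q(1-\Sigma)(1_{Q^+}\nabla F)+\mathsf e+\mathsf e'.$$
*The forms $\mathsf e,\mathsf e'$ are supported in $Q^2$ and satisfy*
$$|\mathsf e|_2\le C,\qquad|\mathsf e|_1\le\varepsilon,\qquad|\mathsf e'|_2\le C_\varepsilon .$$
*For each fixed $r$, $\ |\mathsf e'|_{[r]}\to0$ as $k\to\infty$, uniformly in $N$, $Q$ and $F$.*

*Proof.* A quantity is *negligible* if it is $O(e^{-k^2})$.

Twice we will compensate changes of particle number by using the marked sites of a set $A$. Order $T\cap A$ uniformly at random, subject to the occupied sites coming first. Let $n$ be the number of occupied ones. Let $\zeta$ consist of $T\cap A$, the ordering, and $\eta$ off $T\cap A$. Given $\zeta$, the variable $n$ is binomial with parameters $\mathsf m=|T\cap A|$ and $p$.

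We write functions of $\eta$ as functions of $(\zeta,n)$, with the second argument truncated to $[0,\mathsf m]$. If $|j|+|n-p\mathsf m|\le c\mathsf m$, a shift of $n$ by $j$ changes the logarithm of its probability by at most
$$C|j|\,(|j|+|n-p\mathsf m|)/\mathsf m.\tag{5.1}$$

**Step 1: truncation.** Resample $\eta$ given $(|\eta|_{Q^5},\eta_{(Q^5)^c})$, and call the result $\eta'$. We claim that $\theta^{-k/2}(F(\eta)-F(\eta'))$ is tight as $k\to\infty$, uniformly in the data. By Lévy's truncation inequality, it suffices to prove that $X(\eta)-X(\eta')\to0$ in probability whenever $X=e^{itF}$ and $t=o(\theta^{-k/2})$.

Let $A$ be a $k$-block in $Q^8\setminus Q^7$. Put $\nu=|\eta|_{Q^6}-\lfloor E|\eta|_{Q^6}\rfloor$. By (M1), $M^{-k/2}\nu$ is tight. Define
$$\hat X(\zeta,n)=X(\zeta,n-\nu).$$
For large $a$, let $\vartheta$ be a Lipschitz cutoff of $\nu/(aM^{k/2})$, multiplied by the indicator of $\{\mathsf m\ge cM^k,\ |n-p\mathsf m|\le aM^{k/2}\}$.

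Adding a particle at $y\in Q^6$ acts on $\hat X$ as an exchange between $y$ and a uniformly chosen occupied marked site of $A$. Hence (5.1) and Lemma 4.4, with $w=\theta^{-k}$, give
$$\sum_{y\in Q^6}\|D_y(\vartheta\hat X)\|^2\le\frac C{a^2}+C_a\sum_{y\in Q^6}\mathrm{Av}_{y'\in A}\|\nabla_{yy'}X\|^2\le\frac C{a^2}+C_a\theta^kt^2+o(1).$$

Apply (M3) with $U=Q^5$, holding fixed the independent randomness that generates the marks and the ordering. Let $k\to\infty$ and then $a\to\infty$. We obtain a function $Y$, not depending on $\eta_{Q^5}$, with $\hat X-Y\to0$ in probability.

By (5.1), the law of $(\zeta,n+\nu)$ is contiguous to that of $(\zeta,n)$. So $X-Y(\zeta,n+\nu)\to0$ in probability. The last function depends on $\eta_{Q^5}$ only through $|\eta|_{Q^5}$. This proves the claim.

Subtract from $F$ its conditional median given $(|\eta|_{Q^5},\eta_{(Q^5)^c})$, and truncate at $\pm C_\varepsilon\theta^{k/2}$. Call the result $F'$. For $e\subset Q^5$ we have $|\nabla_eF'|\le|\nabla_eF|$. The two gradients agree outside an event whose probability is as small as we wish. Thus, for large $C_\varepsilon$, the form
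$$\mathsf e=\chi_Q(1-\Sigma)(1_{Q^5}\nabla F'-1_{Q^+}\nabla F)$$
has the required bounds. Edges outside $Q^5$ contribute negligibly to it, by (4.4).

**Step 2: definition of $G$.** Put $u=u_{F'}1_{Q^2}$ and
$$F''=E[F'\mid\eta_{Q^2}],\qquad\tilde F=F''-\ell_u,\qquad G=\int_0^1E\big[\tilde F\mid\eta_{\{\chi_Q>t\}}\big]\,dt .$$
These functions are bounded by $C_\varepsilon C^k$. Let $w(z)=(\mathrm{osc}_{B(z,2)}\chi_Q)^2\,1_{Q^1}(z)$.

By the Markov property, $\nabla_e$ commutes with conditioning on any set that contains $B(e,1)$. Also, $h_z$ is determined by $\eta_{Q^2}$ up to a negligible error when $d(z,Q^1)\le L^k/2$. So on the edges in that region, $\nabla\tilde F$ has $|\cdot|_2$-norm at most $C$. Likewise, $u_{\tilde F}(z)=u(z)-Eu(z^*)$ up to a negligible error. By (4.5),
$$\sum_zw(z)\,u_{\tilde F}(z)^2\le C\kappa^k.\tag{5.2}$$

**Step 3: the cost of inserting a particle.** Let $\Lambda(z)=\|D_{z^*}\tilde F\|$. We claim that
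$$\sum_zw(z)\Lambda(z)^2\le C_\varepsilon.\tag{5.3}$$

Take a $k$-block $A_0\subset Q^4\setminus Q^3$. Outside a negligible event, $B(z^*,1)\subset Q^2$ and $y^*\notin Q^2$ for all $y\in A_0$. Let $\mathcal H$ be generated by $T$ and by $\eta$ off $\{z^*\}\cup(T\setminus Q^2)$. By exchangeability,
$$p(1-p)\,E[D_{z^*}F'\mid\mathcal H]=E[F'(\eta_{y^*}-p)\mid\mathcal H]+E[(\eta_{y^*}-p)\nabla_{z^*y^*}F'\mid\mathcal H].$$
Average over $y\in A_0$, and use $\|\mathrm{Av}_y(\eta_{y^*}-p)\|^2\le CM^{-k}$. The variable $D_{z^*}F''$ is a further conditional expectation of $E[D_{z^*}F'\mid\mathcal H]$. Hence
$$\|D_{z^*}F''\|^2\le C_\varepsilon R^k+C\,\mathrm{Av}_{y\in A_0}\|\nabla_{z^*y^*}F'\|^2 .$$
Sum against $w$, using $\sum w\le CR^{-k}$ and Lemma 4.4 on $Q^4$.

The contribution of $\ell_u$ to $\Lambda(z)$ is $\|u(z^*)\|$. Up to negligible terms, $|u(z)|\le\|D_{z^*}F''\|$, and $u(z^*)-u(z)$ is estimated as in (5.2). This proves (5.3).

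**Step 4: the boundary term.** Let $z\in S\subset Q^1$. Put
$$\mathrm{err}(z)=k^C\max_{e\subset B(z,k^C)}\|\nabla_e\tilde F\|+e^{-k^2}.$$
Since $\max w\le C\kappa^k$, we have $\sum_zw(z)\,\mathrm{err}(z)^2\to0$. We claim that
$$\|D_zE[\tilde F\mid\eta_S]\|\le C\Lambda(z)+C\,\mathrm{err}(z),\tag{5.4}$$
and that, for $|\phi|\le1$ depending on sites at bounded distance from $z$,
$$\big|E\big[\phi\,D_zE[\tilde F\mid\eta_S]\big]\big|\le C|u_{\tilde F}(z)|+o(1)\Lambda(z)+C\,\mathrm{err}(z).\tag{5.5}$$

Take $r$ to be a power of $k$ so large that the errors in Lemma 4.3 are negligible. Put $B=B(z,3r)$ and $A=B(z,r^{10d})\setminus B(z,4r)$, and use the coordinates $(\zeta,n)$ for this $A$. By (5.1), shifts of size at most $2|B|$ have density $1+o(1)$ outside a negligible event. Set
$$\hat F(\zeta,n)=\tilde F(\zeta,n-|\eta|_B).$$
Let $H$ be the conditional expectation of $\hat F$ given all variables except $\eta_{B(z,2r)}$. Flips in $B$ act on $\hat F$ as exchanges. So (4.3) and (M3) give $\|\hat F-H\|\le C\,\mathrm{err}(z)$, and therefore
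$$\|\tilde F-H(\zeta,n+|\eta|_B)\|\le C\,\mathrm{err}(z).\tag{5.6}$$

Let $H'(\zeta,n)=H(\zeta,n+1)-H(\zeta,n)$. It is within $C\,\mathrm{err}(z)$ of the corresponding increment of $\hat F$. Up to a density $1+o(1)$ and a negligible event, that increment has the law of $D_y\tilde F$ with $y$ uniform in $T\cap A$. Exchanging $y$ with $z^*$ preserves the measure, and changes $\tilde F$ by at most $C\,\mathrm{err}(z)$ in norm. Hence
$$\|H'\|\le C\Lambda+C\,\mathrm{err},\qquad|EH'-u_{\tilde F}(z)|\le o(1)\Lambda+C\,\mathrm{err}.\tag{5.7}$$

With $S'=S\setminus\{z\}$, we have
$$D_zE[\tilde F\mid\eta_S]=\mathrm{Cov}(\tilde F,\eta_z\mid\eta_{S'})\big/\mathrm{Var}(\eta_z\mid\eta_{S'}),$$
and the denominator is at least $c$. Let $\mathcal O$ be generated by $\eta$ on $S'\cup B(z,r)^c$, together with the marks in $A$ and the ordering. By (M2) and (5.6), the covariance is within $C\,\mathrm{err}$ of $E[Y\mid\eta_{S'}]$ in norm, where
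$$Y=\sum_{i\ge0}\gamma_i\,H'\big(\zeta,\,n+|\eta|_{B\setminus B(z,r)}+i\big),\qquad\gamma_i=\mathrm{Cov}\big(1\{|\eta|_{B(z,r)}>i\},\eta_z\mid\mathcal O\big).$$

The $\gamma_i$ depend only on $\eta_{B(z,r+1)}$, and they are nonnegative by the FKG inequality. Their sum $\gamma=\mathrm{Cov}(|\eta|_{B(z,r)},\eta_z\mid\mathcal O)$ satisfies $\|\gamma\|\le C$, by (M2).

Given $\zeta$, all the shifts in $Y$ are fixed. So, up to negligible errors,
$$E[Y^2\mid\zeta]\le2\gamma^2E[H'^2\mid\zeta],\qquad\big|E[Y\mid\zeta]-\gamma E[H'\mid\zeta]\big|\le o(1)\,\gamma\,E[H'^2\mid\zeta]^{1/2}.$$
The conditional moments of $H'$ do not depend on $\eta_{B(z,2r)}$. By (M1), they are independent of $\eta_{B(z,r+1)}$ up to a negligible error. The first inequality and (5.7) now give (5.4).

For (5.5), we must test $Y$ against $E[\phi\mid\eta_{S'}]/\mathrm{Var}(\eta_z\mid\eta_{S'})$. By (M2), this can be replaced by a bounded function of $\eta_{B(z,r)}$. The second inequality and (5.7) then apply.

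**Step 5: conclusion.** Fix $e$, and split the integral defining $\nabla_eG$ according to the set $S=\{\chi_Q>t\}$.

If $S$ misses $e$, the contribution is zero.

If $S\supset B(e,1)$, the integrand is $E[\nabla_e(F'-\ell_u)\mid\eta_S]$. This part of $\nabla G$ is bounded in $|\cdot|_2$. In $|\cdot|_{[r]}$, it differs by $o(1)$ from $\chi_Q(1-\Sigma)(1_{Q^5}\nabla F')$, because $\max|\nabla\chi_Q|\to0$.

The remaining values of $t$ have measure at most $\mathrm{osc}_{B(e,1)}\chi_Q$. For these, write the exchange as two flips and apply (5.4) and (5.5). By (5.2) and (5.3), this part is bounded by $C_\varepsilon$ in $|\cdot|_2$ and tends to zero in $|\cdot|_{[r]}$. ∎

## 6. The conductivity and the local Fick law

### 6.1. The effective Dirichlet form

Fix $p\in\mathcal G$ and a free ultrafilter $\mathcal U$ on the levels $N$. In this subsection limits are taken along $\mathcal U$. The dependence on $\mathcal U$ is removed in §6.3.

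Let $\mathbb H_0$ consist of the sequences of forms of bounded range for which $R^N|\omega|_\infty^2$ is bounded. Let $\mathbb H$ be the Hilbert space they generate under the product $\lim\langle\cdot,\cdot\rangle_{\pi_p}$. Each $\psi\in C(K)$ acts on $\mathbb H$ as a self-adjoint operator, through multiplication by $P_N\psi$.

A *null function* is a sequence $\ell_{w_N}+\sum_xg_{N,x}$, where the second term is a local corrector, $\mathcal E_N(w_N)$ is bounded, and $w_N\to0$ in $L^2(m)$. Let $\mathbb K\subset\mathbb H$ be the closure of the gradients of null functions.

For $\psi\in\mathcal C$, multiplying $w_N(x)$ and $g_{N,x}$ by $P_N\psi(x)$ multiplies the gradient by $\psi$ in $\mathbb H$. Indeed, the error $w_N\nabla P_N\psi$ vanishes by Lemma 4.2, and the other errors vanish by uniform continuity. So $\mathbb K$ is invariant under $C(K)$, and the projection $\Pi$ onto $\mathbb K^\perp$ commutes with $C(K)$. For $v\in\mathcal F$ put
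$$\partial v=\Pi\nabla\ell_v .$$

**Lemma 6.1.** *There is $\sigma(p)$, with $cp(1-p)\le\sigma(p)\le Cp(1-p)$ uniformly in $p$, such that*
$$\langle\psi\,\partial u,\partial v\rangle=\sigma(p)\int\psi\,d\Gamma(u,v),\qquad u,v\in\mathcal F,\ \psi\in C(K).$$

*Proof.* Put $\mathcal A(v)=\|\partial v\|^2$. By (4.2),
$$\|\psi\partial v\|^2\le Cp(1-p)\int\psi^2d\Gamma(v).\tag{6.1}$$
If $F$ is $\ell_v$ plus a null function, then $u_F\to v$ in $L^2(m)$. Thus (4.5) and Lemma 4.1 give $\mathcal A(v)\ge cp(1-p)\mathcal E(v)$.

Let $v$ be continuous and $\phi\in C^1$. Then $P_N\phi(v)-\phi(P_Nv)$ has bounded energy and tends to zero. Hence $\partial\phi(v)=\phi'(v)\partial v$, and the product rule follows. So $\mathcal A$ is Markovian, and it is strongly local by (6.1). By the product rule, its energy measure is $\psi\mapsto\langle\psi\partial v,\partial v\rangle$. By (6.1) and (K3), this measure does not charge faces of cells.

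Suppose that $\psi$ is supported in a cell $Q$, away from its faces. Then $\|\psi\partial v\|$ is the distance from $\psi\nabla\ell_v$ to $\psi'\mathbb K$, where $\psi'$ is a similar cutoff equal to $1$ on $\mathrm{supp}\,\psi$. An isometry of cells preserves this distance, by the symmetry of the rates and (M1). So (K4) applies. ∎

### 6.2. The cell estimate

Say that $\mu$ is *$\varepsilon$-close to $\pi_p$ on $Q^+$* if their marginals on $B(x,1/\varepsilon)$ differ by at most $\varepsilon$ in total variation, for every $x\in Q^+$. By (M1), $\pi_{p'}$ has this property for all $N$ and $Q$ once $p'$ is near $p$. Put $\mathcal I_Q=R^N\sum_{x\in Q^+}g_x(\mu)^2$, so that $\sum_Q\mathcal I_Q\le C\mathcal I(\mu)$.

**Lemma 6.2.** *Let $p\in\mathcal G$ and $\delta>0$. There are $\varepsilon>0$ and $\mathcal N\in\mathcal U$ with the following property. Let $k+n_0\in\mathcal N$ and $N\ge k+n_0$, and let $Q$ be a $k$-block. Let $v\in\mathcal F$ be harmonic in the interior of $Q^+$, with $\Gamma(v)(Q^+)\le1$.*

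*Then there are a form $J$ on $Q^2$ and a function $G$ of $\eta_{Q^2}$, with $R^N\|G\|_\infty^2\le C_k$, such that every $\mu$ that is $\varepsilon$-close to $\pi_p$ on $Q^+$ satisfies:*

1. $\|\chi_QJ-\chi_Q\nabla\ell_v-\nabla G\|_\mu\le\delta$;
2. $\|\sqrt{\chi_Q}\,J\|_\mu^2\le\sigma(p)\int\psi_Q\,d\Gamma(v)+\delta$;
3. $\big|\langle\chi_QJ,\xi\rangle_\mu-\mathsf D(p)\int\psi_Q\,d\Gamma(I_NU_\mu,v)\big|\le\delta\,\mathcal I_Q^{1/2}$.

*Proof.* **Reduction.** It suffices to treat one arrangement of cells. Rescale it to level $n_0$, so that $Q^+$ becomes part of $V_{k+n_0}$. All energies change by one common factor, which we suppress. By (M1), a bounded-range form on $Q^3$ has the same limiting norm in both graphs.

Modulo constants, the allowed functions $v$ are precompact for the seminorm $\Gamma(v)(Q^3)^{1/2}$. This follows from Lemma 4.1(c) and Caccioppoli's inequality $\int\phi^2d\Gamma(v)\le4\int v^2d\Gamma(\phi)$. A small change of $v$ in this seminorm changes (1)–(3) only slightly. So we may fix a single $v\in\mathcal F$. Write $\psi=\psi_Q$.

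**Choice of $J$ and $G$.** Choose a null function $G^0$ such that $J=\nabla(\ell_v+G^0)$ satisfies $\|J-\partial v\|\le c\delta$. Let $G$ be the null function with $\nabla G=\psi\nabla G^0$ constructed in §6.1. The forms in (1) and (2) have bounded range. Hence both inequalities hold for small $\varepsilon$ and $\mathcal U$-almost every level.

**Proof of (3).** If the assertion fails, there are counterexamples $\mu$ for which $\varepsilon\to0$ along $\mathcal U$. Define
$$\Xi(\omega)=\lim\,\mathcal I_Q^{-1/2}\langle\omega,\xi\rangle_\mu$$
for $\omega\in\mathbb H_0$ supported in $Q^2$. Since $|\Xi(\omega)|\le C\|\omega\|$, it extends to the closure of these forms in $\mathbb H$.

Let $u_k$ be $\mathcal I_Q^{-1/2}(U_\mu-\mathrm{Av}_{Q^+}U_\mu)$, multiplied by a cutoff from $\mathcal C$ that equals $1$ on $Q^3$. It has bounded energy, by (4.5) and Lemma 4.2. Let $u\in\mathcal F$ be its limit, and set
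$$\Xi'(\omega)=\Xi(\omega)-\frac{\langle\omega,\nabla\ell_{u_k}\rangle}{p(1-p)}.$$
We will show that $\Xi'(\psi\partial v)=0$. Since $\nabla\ell_{u_k}-\nabla\ell_u\in\mathbb K$, Lemma 6.1 then gives $\Xi(\psi\partial v)=\mathsf D(p)\int\psi\,d\Gamma(u,v)$. This contradicts the failure of (3).

Fix a large $j$ and a small $\varepsilon'>0$. For each $j$-block $Q'$ whose cutoff meets $Q^2$, let $f_{Q'}$ be the density of $\mu$ with respect to $\pi_p$ on $Q'^{10}$. Eventually $f_{Q'}\le2$. So Cauchy–Schwarz gives $\|\nabla_ef_{Q'}\|^2\le Ci_e$ for $e\subset Q'^+$.

Apply Proposition 5.1 at level $j$, with parameter $\varepsilon'$, to each $\mathcal I_Q^{-1/2}f_{Q'}$, and sum over $Q'$. The sum of the resulting functions is a local corrector. Let $X_j\in\mathbb K$ be its gradient.

Pair the main terms of Proposition 5.1 with $\omega\in\mathbb H_0$. By (3.1), (4.4) and $\sum\chi_{Q'}=1$, they add up to $\Xi'(\omega)$, with an error tending to zero as $j\to\infty$. Thus
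$$\langle\omega,X_j\rangle=\Xi'(\omega)+\mathsf e_j(\omega)+\mathsf e_j'(\omega),$$
where the functionals $\mathsf e_j$ and $\mathsf e_j'$ have norms at most $C$ and $C_{\varepsilon'}$. For each $\omega\in\mathbb H_0$,
$$|\mathsf e_j(\omega)|\le C_\omega\varepsilon',\qquad\lim_{j\to\infty}\mathsf e_j'(\omega)=0 .$$
By uniform boundedness, the last limit also holds at $\psi\partial v$, which is orthogonal to $X_j$. Hence, for every such $\omega$,
$$|\Xi'(\psi\partial v)|\le C\|\psi\partial v-\omega\|+C_\omega\varepsilon' .$$
Let $\varepsilon'\to0$, and then $\omega\to\psi\partial v$. ∎

### 6.3. Gluing, and proof of Theorem 1

Let $\mathcal E(\varphi)\le1$ and fix $k$. Let $v_Q$ be the harmonic replacement of $\varphi$ in the interior of $Q^+$. Then
$$\sum_Q\mathcal E(\varphi-v_Q)\to0\qquad(N\to\infty).$$
Indeed, for $\varphi$ in the domain of $\Delta$, the Poincaré inequality bounds the sum by $C\theta^{k-N}\|\Delta\varphi\|_2^2$. In general the sum is at most $C\mathcal E(\varphi)$, so the claim follows by density.

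Take coefficients $a_Q\in[0,1]$, and parameters $p_Q$ from a finite subset of $\mathcal G$. Since $\mathcal U$ is a filter, one $k$ serves for all these parameters in Lemma 6.2. Suppose that $\mu$ is sufficiently close to $\pi_{p_Q}$ on $Q^+$ whenever $a_Q>0$. Apply Lemma 6.2 to each $v_Q$ by homogeneity, and put
$$\omega=\sum a_Q\chi_QJ_Q,\qquad G=\sum a_QG_Q,\qquad\chi=\sum a_Q\chi_Q .$$
Then $G$ is a local corrector. The sets $Q^+$ have bounded overlap, so for **all** large $N$,
$$\|\omega-\chi\nabla\ell_\varphi-\nabla G\|_\mu\le C\delta,\tag{6.2}$$
$$\|\omega\|_\mu^2\le\sum a_Q\|\sqrt{\chi_Q}J_Q\|_\mu^2\le\sum a_Q\sigma(p_Q)\!\int\psi_Q\,d\Gamma(\varphi)+C\delta,\tag{6.3}$$
$$\Big|\langle\omega,\xi\rangle_\mu-\sum a_Q\mathsf D(p_Q)\!\int\psi_Q\,d\Gamma(I_NU_\mu,\varphi)\Big|\le C\delta\,\mathcal I(\mu)^{1/2}.\tag{6.4}$$

*Proof of Theorem 1.* Take $\mathcal E(\varphi)=1$, $a_Q=1$ and $p_Q=p$, and let $p'$ be near $p$. By (6.2) and (6.3),
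$$\limsup_N\|\nabla(\ell_\varphi+G)\|_{\pi_{p'}}^2\le\sigma(p)+C\delta .$$

Conversely, let $F$ be $\ell_\varphi$ plus a null function, along any free ultrafilter. Apply (6.4) to $\mu=(1+t(F-E_{\pi_{p'}}F))\pi_{p'}$, and let $t\to0$ at fixed $N$. Since $I_Nu_F\to\varphi$ weakly, we get
$$p'(1-p')\,\mathsf D(p)\le\big(\sqrt{\sigma(p)+C\delta}+C\delta\big)\lim\|\nabla F\|_{\pi_{p'}}.$$
For $p'=p$, these two bounds give the variational formula and its independence of $\mathcal U$. Letting $p'\to p$ gives continuity. The bounds on $\mathsf D$ are in Lemma 6.1. ∎

### 6.4. Fick's law for almost stationary measures

Define the boundary defect
$$\mathsf d(\mu)=\sum_\pm\mathrm{Av}_{a\in\partial_\pm V_N}E_{\pi_{p_\pm}}\big|D_a(d\mu/d\pi_{p_\pm})\big| .$$
A sequence $\mu_N$, possibly along a subsequence of levels, is *admissible* if:

- **(A1)** $\mathcal I(\mu_N)$ is bounded;
- **(A2)** $\langle\xi,\nabla G_N\rangle_{\mu_N}\to0$ for every local corrector that does not depend on the reservoir sites;
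- **(A3)** $\mathsf d(\mu_N)\to0$, in the case $b<b_*$.

A triple $(\varrho,\mathsf j,I)\in\mathcal M\times\mathcal F^*\times[0,\infty)$ is a *state* if, for some admissible sequence,
$$\eta\to\varrho\ \text{in probability},\qquad\langle\xi,\nabla\ell_\varphi\rangle_{\mu_N}\to\mathsf j(\varphi)\ \ (\varphi\in\mathcal F),\qquad\mathcal I(\mu_N)\to I .$$

**Proposition 6.3.** *Let $(\varrho,\mathsf j,I)$ be a state. Put $q=\mathsf p(\varrho)\in\mathcal F$ and*
$$\mathcal D=\int_{\{q\in\mathcal G\}}\frac{\mathsf D(q)}{q(1-q)}\,d\Gamma(q).$$
*Then $\mathcal D\le I$, and for every $\varphi\in\mathcal F$,*
$$|\mathsf j(\varphi)-\mathcal E(\Phi(\varrho),\varphi)|^2\le C\,(I-\mathcal D)\,\Gamma(\varphi)(\{q\notin\mathcal G\}).\tag{6.5}$$
*If $b<b_*$, then $q$ has boundary values $p_\pm$.*

*Proof.* Write $U=U_{\mu_N}$. Let $a:[0,1]\to[0,1]$ be continuous, with compact support in $\mathcal G$. Cover its support by finitely many intervals. Choose them so short that $\sigma$ and $\mathsf D$ vary by at most $\delta$ on each, and that all their Gibbs measures are $\varepsilon/2$-close to the central one, with $\varepsilon$ as in Lemma 6.2.

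Use typical sites for the weights $R^{-N}\Gamma(\varphi)(B(x,C))$. These are diffuse for $\varphi\in\mathcal C$, and Proposition 4.6(c) extends to all $\varphi$ by density. Put $a_Q=\min_{Q^+}a(U)$ if $Q^+$ contains a typical site and no reservoir site. Otherwise put $a_Q=0$. By (K3), the discarded blocks carry vanishing $\Gamma(\varphi)$-mass.

On the retained blocks, the oscillation of $U$ tends to zero. Proposition 4.6(c) provides the closeness needed in (6.2)–(6.4). Moreover, $\chi\le a(U)$ and $\|(a(U)-\chi)\nabla\ell_\varphi\|_{\mu_N}\to0$.

Let $\Psi_a'=a\mathsf D$. Up to $O(\delta)+o(1)$, the sum in (6.4) is $\mathcal E(\Psi_a(I_NU),\varphi)$. This tends to $\mathcal E(\Psi_a(q),\varphi)$ by weak convergence. By (6.2) and (A2), letting $\delta\to0$,
$$\lim_N\langle\xi,a(U)\nabla\ell_\varphi\rangle_{\mu_N}=\mathcal E(\Psi_a(q),\varphi).\tag{6.6}$$

Next,
$$\|\sqrt{a(U)}\,\xi\|^2\ge2\langle\omega,\xi\rangle-\sum a_Q\|\sqrt{\chi_Q}J_Q\|^2 .$$
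Use (6.3), (6.4) and Lemma 4.1(c), taking for $\varphi$ a truncation of $\lambda(q)$ that is inactive where $a(q)>0$. This gives
$$\liminf_N\|\sqrt{a(U)}\,\xi\|_{\mu_N}^2\ge\mathcal D_a:=\int\frac{a(q)\mathsf D(q)}{q(1-q)}\,d\Gamma(q).$$
By (6.6), Cauchy–Schwarz and (4.2), every $\varphi$ satisfies
$$|\mathsf j(\varphi)-\mathcal E(\Psi_a(q),\varphi)|^2\le C(I-\mathcal D_a)\int(1-a(q))\,d\Gamma(\varphi).$$
Letting $a\uparrow1_{\mathcal G}$ proves $\mathcal D\le I$ and (6.5).

Finally, let $b<b_*$. Apply the one-block argument with the face weights. Condition (A3) forces $\hat p=p_\pm$, so $\mathrm{Av}_{\partial_\pm V_N}|U-p_\pm|\to0$. By Lemma 4.2(c),
$$R^n\sum_{Q\in\partial_\pm V_n}(P_nq(Q)-p_\pm)^2\le C .$$
Thus resetting $P_nq$ to $p_\pm$ on $\partial_\pm V_n$ keeps its energy bounded. The interpolations of the reset functions equal $p_\pm$ near the faces and converge weakly to $q$. A closed affine subspace is weakly closed, so $q$ has the stated boundary values. ∎

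## 7. Hydrodynamic limits of the empirical density

In this section the initial laws are arbitrary, and $\mu_t$ is the law of $\eta_t^N$. A *cylinder function* on $\mathcal M$ has the form
$$Z(\varrho)=\mathsf z\big((\varrho,\varphi_1),\dots,(\varrho,\varphi_l)\big),\qquad\mathsf z\in C^{1,1},\quad\varphi_i\in\mathcal F_b .$$
Its derivative is $Z'=\sum_i\partial_i\mathsf z\,\varphi_i$. We call $Z$ *simple* if the $\varphi_i$ are continuous and, when $b<b_*$, vanish near the two faces.

### 7.1. Tightness

Fix a continuous $\bar\varphi\in\mathcal F$ equal to $\lambda(p_\pm)$ near $\partial_\pm K$. Define
$$\mathcal S_N(\mu)=M^{-N}\mathrm{Ent}(\mu\mid\pi_{1/2})-E_\mu(\eta,\bar\varphi),\qquad\mathcal S(\varrho)=\int(s(\varrho)-\varrho\bar\varphi)\,dm .$$
Both are uniformly bounded. Differentiate $\mathcal S_N$, using detailed balance and the inequality $(x-y)\log(x/y)\ge2(x-y)^2/(x+y)$. This gives
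$$\frac d{dt}\mathcal S_N(\mu_t)\le-\mathcal I(\mu_t)+\langle\xi,\nabla\ell_{\bar\varphi}\rangle_{\mu_t}-c\,(b_*/b)^N\mathsf d(\mu_t)^2.\tag{7.1}$$
Consequently,
$$\int_0^t\big(\mathcal I(\mu_u)+(b_*/b)^N\mathsf d(\mu_u)^2\big)\,du\le C(1+t).\tag{7.2}$$

For simple $Z$, Taylor's formula and (3.1) give
$$E_{\mu_t}Z-E_{\mu_{t'}}Z=-\int_{t'}^t\sum_i\langle\xi,\partial_i\mathsf z\,\nabla\ell_{\varphi_i}\rangle_{\mu_u}\,du+o(1).\tag{7.3}$$
The reservoir term is zero if $b<b_*$, and it is $O((b_*/b)^N)$ otherwise.

By (7.2), the left side of (7.3) is $O(|t-t'|^{1/2})+o(1)$ on bounded time intervals. Simple functions are dense in $C(\mathcal M)$. So every subsequence has a further subsequence along which the laws of $\eta_t^N$ converge, locally uniformly in $t$, to a continuous family $(\mathbb Q_t)$.

### 7.2. Identification of limit points

**Lemma 7.1.** *Let $\bar\mu_N$ be the average of $\mu_u$ over $[\tau_N,t]$, where $\tau_N\to\tau<t$. Along a subsequence there is a random state $(\varrho,\mathsf j,I)$ such that $\varrho$ has law $(t-\tau)^{-1}\int_\tau^t\mathbb Q_u\,du$, and*
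$$\mathbf EI\le\liminf\mathcal I(\bar\mu_N),\qquad\langle\xi,Y\nabla\ell_\varphi\rangle_{\bar\mu_N}\to\mathbf E[Y(\varrho)\,\mathsf j(\varphi)]$$
*for all $Y\in C(\mathcal M)$ and $\varphi\in\mathcal F$.*

*Proof.* By convexity and (7.2), $\bar\mu_N$ satisfies (A1) and (A3).

Take a fine, finite partition of unity on $\mathcal M$ by smooth cylinder functions whose $\varphi_i$ are continuous and vanish near the two faces. Mix it with a small multiple of the uniform partition, so that its members $Z_i$ are strictly positive. Let $\mu^i_N$ be $Z_i\bar\mu_N$, normalized.

We have $\xi=2\tanh(\frac12\nabla\log f)$ and $R^N|\nabla Z_i|_\infty^2\le CM^{-2N}$. So the force of $\mu_N^i$ differs from that of $\bar\mu_N$ by $o(1)$ in norm, and
$$\sum_i\bar\mu_N(Z_i)\,\mathcal I(\mu_N^i)=\mathcal I(\bar\mu_N)+o(1).\tag{7.4}$$

Each $\mu_N^i$ is admissible. Condition (A3) holds because $Z_i$ does not depend on the reservoir sites. For (A2), a local corrector satisfies $\|G\|_\infty\le CM^N\theta^{-N/2}$. Hence
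$$\langle\xi,Z_i\nabla G\rangle_{\bar\mu_N}=\langle\xi,\nabla(Z_iG)\rangle_{\bar\mu_N}+o(1).$$
By (3.1) and Dynkin's formula, the first term on the right is $O(M^{-N}\|G\|_\infty)=o(1)$.

Take a sequence of such partitions, with mesh and mixing parameter tending to zero, and pass to a diagonal subsequence in $N$. Each index $i$ yields a limit $(\mathbb Q^i,\mathsf j^i,I^i)$, where $\mathbb Q^i$ is the limiting law of the profile and $\|\mathsf j^i\|^2\le CI^i$. Give this triple the weight $\lim\bar\mu_N(Z_i)$.

By (7.4), the resulting probability measures on triples are tight, with the weak topology on $\mathcal F^*$, and $\mathsf j(\varphi)$ is uniformly integrable. Take a weak limit as the partitions become finer. Its first coordinate is almost surely a Dirac mass $\delta_\varrho$. The assertions on expectations follow from (7.4) and Cauchy–Schwarz, since the averaged variance of $Y$ under $\mathbb Q^i$ tends to zero.

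Almost every triple under the limit is a limit of triples $(\mathbb Q^i,\mathsf j^i,I^i)$. Condition (A2) says that, for each range, a supremum over the unit ball of correctors tends to zero. So admissibility consists of countably many numerical conditions. A diagonal choice then shows that the limiting triple is a state. ∎

**Proposition 7.2.** *We have $\int_0^t\!\int\mathcal E(\Phi(\varrho))\,d\mathbb Q_u\,du\le C(1+t)$, and for every cylinder function $Z$,*
$$\mathbb Q_t(Z)-\mathbb Q_0(Z)=-\int_0^t\!\!\int\mathcal E\big(\Phi(\varrho),Z'(\varrho)\big)\,d\mathbb Q_u\,du.\tag{7.5}$$
*If $b<b_*$, then $\Phi(\varrho)$ has boundary values $\Psi(p_\pm)$ almost everywhere for $d\mathbb Q_u\,du$.*

*Proof.* For small $\varepsilon>0$, use (7.2) to choose $\tau_N\le\varepsilon$ with $\mathcal I(\mu_{\tau_N})\le C/\varepsilon$. Assume $\tau_N\to\tau$ and apply Lemma 7.1. By (7.3) and density,
$$\mathbb Q_\tau(Z)-\mathbb Q_t(Z)=(t-\tau)\,\mathbf E\,\mathsf j(Z'(\varrho))\tag{7.6}$$
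for all cylinder functions.

Proposition 4.6(a) gives $\mathcal S_N(\mu_{\tau_N})\to\mathbb Q_\tau(\mathcal S)$. Its lower bound applies at time $t$. So (7.1) and the convexity of $\mathcal I$ give
$$(t-\tau)\,\mathbf EI\le\mathbb Q_\tau(\mathcal S)-\mathbb Q_t(\mathcal S)+(t-\tau)\,\mathbf E\,\mathsf j(\bar\varphi).\tag{7.7}$$

We now extend (7.6) to truncations of $\mathcal S$. For $A>\|\bar\varphi\|_\infty$, let $\lambda_A$ be $\lambda(\mathsf p(\varrho))$ truncated at $\pm A$. By Propositions 4.6(b) and 6.3, $\lambda_A-\bar\varphi\in\mathcal F_b$ almost surely, with squared norm at most $C_A(1+I)$.

On the convex set $\{\varphi\in\mathcal F_b:|\varphi+\bar\varphi|\le A\}$, consider the functional
$$(\varrho,\varphi)-\int\mathsf P(\varphi+\bar\varphi)\,dm-\tfrac\delta2\|\varphi\|_{\mathcal F}^2 .$$
Let $Z_{\delta,l}(\varrho)$ be its maximum within the span of the first $l$ elements of a dense sequence of that set. By strong concavity, $Z_{\delta,l}$ is a cylinder function whose derivative is the maximizer. As $l\to\infty$, the maximizers converge in $\mathcal F$ to the maximizer $\varphi_\delta$ over the whole set.

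For $\delta=0$, the unique maximizer is $\lambda_A-\bar\varphi$. It follows that $\|\varphi_\delta\|_{\mathcal F}\le\|\lambda_A-\bar\varphi\|_{\mathcal F}$, and that $\varphi_\delta\to\lambda_A-\bar\varphi$ weakly as $\delta\to0$. Also, $Z_{\delta,l}\to\mathcal S$ boundedly and pointwise as $l\to\infty$, $\delta\to0$ and $A\to\infty$, in that order. So (7.6) and (7.7) yield
$$\mathbf EI\le\lim_{A\to\infty}\mathbf E\,\mathsf j(\lambda_A).$$

The set $\{\mathsf p(\varrho)\notin\mathcal G\}$ lies in three level sets of $\lambda_A$. By (K3) and (6.5),
$$\mathsf j(\lambda_A)=\mathcal E(\Phi(\varrho),\lambda_A)\le\mathcal D .$$
Since $\mathcal D\le I$, we conclude that $I=\mathcal D$ almost surely. Then (6.5) gives
$$\mathsf j=\mathcal E(\Phi(\varrho),\cdot)\quad\text{on all of }\mathcal F,\text{ almost surely}.\tag{7.8}$$

Insert this in (7.6). The energy bound follows from Proposition 4.6(b) and (7.2), uniformly in $\varepsilon$. The boundary values follow from Proposition 6.3, because $\Psi$ is Lipschitz. Finally, let $\varepsilon\to0$. ∎

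## 8. Existence and uniqueness of weak solutions

Let $(e_i)$ be an orthonormal eigenbasis of $(\mathcal E,\mathcal F_b)$, with eigenvalues $\nu_i$. If $b<b_*$, all the $\nu_i$ are positive by Lemma 4.2(c), and we put $\bar\Phi=(1-\mathsf h)\Psi(p_-)+\mathsf h\Psi(p_+)$. Otherwise we put $\bar\Phi=0$. Set
$$x_i=(\varrho,e_i),\qquad y_i=(\Phi(\varrho)-\bar\Phi,e_i).$$
Applying (7.5) to $x_i$ and $x_i^2$ gives
$$\frac d{dt}\mathbb Q_t(x_i)=-\nu_i\mathbb Q_t(y_i),\qquad\frac d{dt}\mathbb Q_t(x_i^2)=-2\nu_i\mathbb Q_t(x_iy_i).\tag{8.1}$$

*Proof of Theorem 2.* Let $(\mathbb Q_t)$ and $(\mathbb Q_t')$ be two families that satisfy the conclusions of Proposition 7.2 and start from $\delta_{\rho_0}$. By (8.1), a mode with $\nu_i=0$ stays equal to its initial value. Summing over the other modes gives
$$\sum_{\nu_i>0}\frac1{\nu_i}\iint(x_i-x_i')^2\,d\mathbb Q_t\,d\mathbb Q_t'=-2\int_0^t\!\!\iint\big(\varrho-\varrho',\Phi(\varrho)-\Phi(\varrho')\big)\,d\mathbb Q_u\,d\mathbb Q_u'\,du\le0,$$
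because $\Phi$ is nondecreasing. Thus $\mathbb Q_t$ and $\mathbb Q_t'$ are the same Dirac mass.

Taking the two families equal shows that every limit point is $(\delta_{\rho_t})$ for some weak solution $\rho$. Conversely, each weak solution defines such a family, so the weak solution is unique. Convergence along the full sequence follows. ∎

*Proof of Theorem 3.* Start from the stationary measures, so that $\mathbb Q_t=\mathbb Q$ for all $t$. By (8.1), $\mathbb Q(y_i)=\mathbb Q(x_iy_i)=0$. Hence
$$\iint\big(\varrho-\varrho',\Phi(\varrho)-\Phi(\varrho')\big)\,d\mathbb Q\,d\mathbb Q=0 .$$
So $\Phi(\varrho)$ is deterministic, and it equals its mean $\bar\Phi$.

Take a continuous $\varphi\in\mathcal F$ equal to $0$ near $\partial_-K$ and to $1$ near $\partial_+K$. The stationary mean current is divergence-free away from the reservoirs. So (3.1) gives $\langle\xi,\nabla\ell_\varphi\rangle=-R^N\mathcal J_N$. By Lemma 7.1 and (7.8), every subsequential limit of this quantity equals
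$$\mathcal E(\bar\Phi,\varphi)=\big(\Psi(p_+)-\Psi(p_-)\big)\mathcal E(\mathsf h).\qquad∎$$

## 9. Generalizations and open problems

The critical reservoir speed $b=b_*$ is not covered. There one expects a nonlinear Robin condition. At coexistence, identifying it would require information on the Gibbs states seen from a face, which our argument does not supply.

We also leave open the density fluctuations. Finally, isotropy of the rates is used only to apply (K4) in Lemma 6.1. Removing it calls for a version of that uniqueness theorem without reflection symmetry.

## Appendix A. The Ising model in a nonzero field

We prove Lemma 4.3. By symmetry, assume $\lambda=\lambda(p)>0$. We use the FKG and Griffiths inequalities and the Lee–Yang theorem [FV]. On $\mathbb Z^d$, (M1) is due to Ott [Ot]. We need it without translation invariance.

**Proof of (M1).** Let $m^+$ and $m^-$ be the means of $\eta_x$ in $B=B(x,r)$ with full and empty boundary conditions. Let $m^0$ be the mean in $B(x,r/2)$ with free boundary condition.

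First we compare $m^+$ with $m^0$. Give each vacancy the weight $z$, so that the physical value is $z=e^{-\lambda}<1$. Let $z\mathcal R(z)$ be the odds that $x$ is vacant. For both boundary conditions, the multivariate Lee–Yang theorem shows that $\mathcal R$ is analytic and bounded by $1$ in the unit disc.

The Taylor coefficients of $\mathcal R$ involve only connected sets containing $x$. So the two functions agree up to order $r/2-2$. Schwarz's lemma gives $|m^+-m^0|\le Ce^{-cr}$.

Now take the empty boundary condition. Open each edge with two vacant endpoints, independently, with probability $1-e^{-2\beta}$. Let $\mathcal X\subset B$ be the set joined to the exterior by open paths, and let $\mathcal X_n$ be its part within open distance $n$ of the exterior.

Explore the first $n$ generations. What remains is an Ising model with empty boundary condition along generation $n$, and free boundary condition elsewhere. Changing that condition from empty to full multiplies the partition function by the conditional mean of $e^{\lambda|\mathcal X\setminus\mathcal X_n|}$. This factor is at most $e^{4d\beta|\mathcal X_n\setminus\mathcal X_{n-1}|}$.

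By Jensen's inequality, $a_n=E|\mathcal X\setminus\mathcal X_n|$ satisfies
$$\lambda a_n\le4d\beta\,(a_{n-1}-a_n).$$
Since $a_0\le Cr^d$, the set $\mathcal X$ meets $B(x,r/2)$ with probability at most $Ce^{-cr}$. Given $\mathcal X$, its complement has free boundary condition. Griffiths' inequality therefore gives $m^-\ge m^0-Ce^{-cr}$.

The statement in total variation follows by monotone coupling. ∎

**Proof of (M2).** Let $\phi$ be increasing. The FKG inequality and the law of total covariance give
$$\mathrm{Cov}(\phi,\eta_y\mid\eta_S)\ge0,\qquad E\,\mathrm{Cov}(\phi,\eta_y\mid\eta_S)\le\mathrm{Cov}(\phi,\eta_y).$$
With (M1), this proves the first assertion.

Reveal the sites of $S'\setminus S$ one at a time. Revealing $y$ changes the conditional mean of $\phi$ by at most $2\,\mathrm{Cov}(\phi,\eta_y)$ in $L^1$. Sum these bounds using (M1). A general $\phi$ is the difference of the increasing functions $\phi+2|\eta|_A$ and $2|\eta|_A$. ∎

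**Proof of (M3).** *Step 1: Glauber dynamics.* We use the recursion of Martinelli and Olivieri [MO]. Couple the heat-bath dynamics on $V_N$ monotonically from all initial states. Let $\delta(t)$ be the supremum, over $N$ and $x$, of the probability that the two extreme copies differ at $x$ at time $t$. By (M1), $\delta(t)\to0$.

If the extreme copies differ somewhere in $B(x,r)$ at time $t$, restart them from the extreme states. Otherwise they agree there with a stationary copy. In that case, bound them by the dynamics in the ball with extreme boundary conditions, started from that copy. This gives
$$\delta(2t)\le Cr^d\delta(t)^2+Ce^{-cr}.$$
Taking $r=C\log(1/\delta(t))$ and iterating yields $\delta(t)\le Ce^{-ct}$. In particular, the spectral gap is bounded below:
$$\mathrm{Var}\,F\le C\sum_{y\in V_N}\|D_yF\|^2.\tag{A.1}$$

*Step 2: a local bound with a loss.* Run the dynamics only in the $s$-neighborhood $U_s$ of $U$, for a time $cs$. Let $\mathcal P$ be its transition operator. By the spectral theorem, $\|F-\mathcal PF\|^2\le Cs\sum_{U_s}\|D_yF\|^2$.

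By Step 1 and finite speed of propagation, two copies that initially differ only in $U$ agree at the end, except with probability $C|U_s|e^{-cs}$. Thus
$$\|F-E[F\mid\eta_{U^c}]\|^2\le Cs\sum_{y\in U_s}\|D_yF\|^2+C|U_s|e^{-cs}\|F\|_\infty^2.\tag{A.2}$$

By (M2), if $F$ does not depend on $\eta_{B(z,s)}$, then $\|D_zE[F\mid\eta_S]\|\le Ce^{-cs}\|F\|_\infty$. Combining this with (A.2) gives, for every $F$ and $S$,
$$\|D_zE[F\mid\eta_S]\|^2\le Cs\sum_{y\in B(z,2s)}\|D_yF\|^2+Ce^{-cs}\|F\|_\infty^2.\tag{A.3}$$

*Step 3: removing the loss.* We may assume that $r$ is large. Put $s=r^{1/(d+2)}$ and $\mathsf E=\sum_{U'}\|D_yF\|^2$. Choose a corridor $U_{i+s}\setminus U_i$ whose $3s$-neighborhood lies in $U'$ and contributes at most $C(s/r)\mathsf E$ to this sum.

Let $F_1$ be the conditional expectation of $F$ given the complement of the corridor. Up to the error allowed in (M3), (A.2) gives $\|F-F_1\|^2\le C\mathsf E$. Using (A.3) next to the corridor and the Markov property elsewhere, we also get
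$$\sum_{y\in U_i}\|D_yF_1\|^2\le\mathsf E+Cs^{d+1}(s/r)\,\mathsf E\le C\mathsf E .$$

By (M1), the configurations on the two sides of the corridor are independent up to $C|U'|e^{-cs}$ in total variation. Apply (A.1) to $F_1$ with the outer configuration held fixed. This approximates $F$, with the required error, by a function that does not depend on $\eta_U$. ∎

## References

[An] R. Anttila, *An approach to sub-Gaussian heat kernel estimates via analysis on metric spaces*, arXiv:2509.04155.

[BB] M. T. Barlow and R. F. Bass, *Brownian motion and harmonic analysis on Sierpinski carpets*, Canad. J. Math. 51 (1999).

[BBK] M. T. Barlow, R. F. Bass and T. Kumagai, *Stability of parabolic Harnack inequalities on metric measure spaces*, J. Math. Soc. Japan 58 (2006).

[BBKT] M. T. Barlow, R. F. Bass, T. Kumagai and A. Teplyaev, *Uniqueness of Brownian motion on Sierpiński carpets*, J. Eur. Math. Soc. 12 (2010).

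[CC1] S. Cao and Z.-Q. Chen, *Convergence of resistances on generalized Sierpiński carpets*, arXiv:2402.01949. Numbering as quoted in [CC2].

[CC2] S. Cao and Z.-Q. Chen, *Stochastic homogenization on generalized unbounded Sierpiński carpets*, arXiv:2612.28573.

[CG] J. P. Chen and P. Gonçalves, *Asymptotic behavior of density in the boundary-driven exclusion process on the Sierpinski gasket*, arXiv:1904.08789.

[Ch1] J. P. Chen, *The moving particle lemma for the exclusion process on a weighted graph*, Electron. Commun. Probab. 22 (2017).

[Ch2] J. P. Chen, *Local ergodicity in the exclusion process on an infinite weighted graph*, arXiv:1705.10290.

[CHT] J. P. Chen, M. Hinz and A. Teplyaev, *From non-symmetric particle systems to non-linear PDEs on fractals*, arXiv:1702.03376.

[ES] R. G. Edwards and A. D. Sokal, *Generalization of the Fortuin–Kasteleyn–Swendsen–Wang representation and Monte Carlo algorithm*, Phys. Rev. D 38 (1988).

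[Fa] A. Faggionato, *Hydrodynamic limit of symmetric exclusion processes in inhomogeneous media*, arXiv:1003.5521.

[FGW] T. Funaki, C. Gu and H. Wang, *Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process*, arXiv:2404.12234.

[FS] M. Fathi and M. Simon, *The gradient flow approach to hydrodynamic limits for the simple exclusion process*, in From Particle Systems to Partial Differential Equations III, Springer, 2016.

[FUY] T. Funaki, K. Uchiyama and H.-T. Yau, *Hydrodynamic limit for lattice gas reversible under Bernoulli measures*, in Nonlinear Stochastic PDEs, Springer, 1996.

[FV] S. Friedli and Y. Velenik, *Statistical Mechanics of Lattice Systems*, Cambridge University Press, 2017.

[Ge] H.-O. Georgii, *Canonical Gibbs Measures*, Lecture Notes in Math. 760, Springer, 1979.

[GPV] M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, *Nonlinear diffusion limit for a system with nearest neighbor interactions*, Comm. Math. Phys. 118 (1988).

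[J1] M. Jara, *Hydrodynamic limit for a zero-range process in the Sierpinski gasket*, Comm. Math. Phys. 288 (2009).

[J2] M. Jara, *Hydrodynamic limit of the exclusion process in inhomogeneous media*, arXiv:0908.4120.

[Ka] N. Kajino, *Remarks on non-diagonality conditions for Sierpinski carpets*, Adv. Stud. Pure Math. 57 (2010).

[MO] F. Martinelli and E. Olivieri, *Approach to equilibrium of Glauber dynamics in the one phase region I*, Comm. Math. Phys. 161 (1994).

[Ot] S. Ott, *Weak mixing and analyticity of the pressure in the Ising model*, Comm. Math. Phys. 377 (2020).

[Re] F. Rezakhanlou, *Hydrodynamic limit for a system with finite range interactions*, Comm. Math. Phys. 129 (1990).

[Va] S. R. S. Varadhan, *Nonlinear diffusion limit for a system with nearest neighbor interactions II*, Pitman Res. Notes Math. 283 (1993).

[Ve] A. Vezzani, *Spontaneous magnetization of the Ising model on the Sierpinski carpet fractal, a rigorous result*, J. Phys. A 36 (2003).

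[vMT] P. van Meurs and K. Tsunoda, *Hydrodynamic limit for Glauber–Kawasaki dynamics on the Sierpiński gasket*, arXiv:2602.19059.

[VY] S. R. S. Varadhan and H.-T. Yau, *Diffusive limit of lattice gas with mixing conditions*, Asian J. Math. 1 (1997).
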